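\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Ran}{\R_{\rm an}}
\newcommand{\Rexp}{\R_{\rm an,exp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\ep}{\varepsilon}
\newcommand{\rd}{\partial}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Ultradifferentiable triangulations of semialgebraic sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M=(M_k)$ be any sequence of positive numbers. We give a necessary and sufficient condition on $M$ for all locally closed semialgebraic, or subanalytic, sets to admit triangulations of Denjoy--Carleman class $C^M$. For the usual classes the condition is non-quasianalyticity. We also determine the sequences for which the triangulation can be chosen definable in $\Rexp$. For those sequences, the result extends to the sets locally definable in that structure.
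\end{abstract}
\maketitle

\section{Introduction}

This paper determines how smooth a triangulation of a semialgebraic set can be made. Ohmoto and Shiota \cite{OS} showed that the realization map can be chosen $C^1$, and asked about the classes $C^k$ ($2\le k\le\infty$) and $C^\omega$. The borderline runs between $C^\infty$ and $C^\omega$, and we locate it exactly.

We first fix the terminology. We work over $\R$, and \emph{definable} refers to one of the o-minimal structures $\Ran$ and $\Rexp$. A locally closed set $X\subset\R^n$ is \emph{locally definable} if each of its points is the centre of a ball meeting $X$ in a definable set. Locally definable subsets of $X$, and maps on $X$, are defined by means of such balls. For $\Ran$ we say \emph{subanalytic}; this covers the locally semialgebraic sets of \cite{OS}.

Let $M=(M_k)$ be an arbitrary sequence of positive numbers. A $C^\infty$ map $F$, on an open set or on a closed simplex, is \emph{of class $C^M$} if locally $|\rd^\alpha F|\le C^{|\alpha|+1}M_{|\alpha|}$ for all $\alpha$. Put
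\[
m(k)=\max\Big\{1,\ \inf_{i\ge k}\,(M_i/i!)^{1/i}\Big\}\qquad(k\ge1).
\]

\subsection{$C^M$ triangulation}
A \emph{triangulation} $(K,f)$ of $X$ consists of a locally finite Euclidean simplicial complex $K$ and a homeomorphism $f:|K|\to X$. We call $X$ \emph{$C^M$-triangulable} if, for every continuous locally definable map $\varphi:X\to\R^p$ and every finite family $\mathcal A$ of locally definable subsets of $X$, there is a triangulation such that
\begin{itemize}
\item $f$ and $\varphi\circ f$ extend to $C^M$ maps on an open neighbourhood of $|K|$;
\item $f$ is a $C^\infty$ embedding on each open simplex;
\item each $f^{-1}(A)$, $A\in\mathcal A$, is a union of open simplices.
\end{itemize}
The obstructions are all visible on one compact semialgebraic surface,
\[
X_0=\{(x,y,z,v)\in[0,\infty)^4\mid x^4+y^4=z^4,\ z^4+v^4=1\}.
\]

\begin{thm}\label{main}
The following are equivalent.
\begin{enumerate}
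\item $\sum_k 1/(k\,m(k))<\infty$.
\item Every locally closed subanalytic set is $C^M$-triangulable.
\item $X_0$ has a triangulation which is $C^M$ on each closed simplex.
\end{enumerate}
\end{thm}

If $(M_k/k!)^{1/k}$ is nondecreasing, as is commonly assumed, then (1) says that $C^M$ is not quasianalytic. Thus the theorem gives triangulations of class $C^\infty$, of every Gevrey class $M_k=k!^s$ with $s>1$, and of class $M_k=k!\,(\log (k+2))^{sk}$ exactly when $s>1$. For general sequences, (1) is strictly stronger than non-quasianalyticity (Remark \ref{examples}). If $X\subset\R^n$ is compact, our complex is finite and lies in $\R^n$; otherwise it lies in $\R^{n+1}$.

The $C^1$ theorem was proved by another method by Czapla and Paw\l ucki \cite{CP}. Paw\l ucki \cite{P1,P2} then obtained every finite order of differentiability, in all o-minimal structures. Recently Fernando, Ghiloni and Paw\l ucki \cite{FGP} constructed $C^\infty$ triangulations of subanalytic sets in low dimensions. They also note that analyticity on closed simplices fails in general.

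\subsection{Definable triangulation}
A $C^\infty$ triangulation of $X_0$ is never subanalytic, since it involves a flat function (Lemma \ref{flat}). To keep the realization map tame, one therefore admits the exponential function. Write $\exp_j$ and $\log_j$ for the $j$-th iterates, and put
\[
L_j(T)=\log T\,\log_2T\cdots\log_{j-1}T\,(\log_jT)^2\qquad(T\ge\exp_j1).
\]
We extend $L_j$ by a constant to smaller $T$.

\begin{thm}\label{main2}
For the structure $\Rexp$, the following are equivalent.
\begin{enumerate}
\item $m\ge cL_j$ for some $j\ge1$ and $c>0$.
\item Every locally closed, locally definable set is $C^M$-triangulable, with $f$ definable on each closed simplex.
\item $X_0$ has a definable triangulation which is $C^M$ on each closed simplex.
\end{enumerate}
\end{thm}

Sections 2 and 3 give the construction for both theorems, Section 4 supplies one lemma for $\Rexp$, and Section 5 proves necessity. Induction over bands with continuous walls is also the scheme of \cite{P1}, and our last step is a variant of the panel beating of \cite{OS}. Exponential substitutions were used for Gevrey parametrizations in \cite{BN,VH}, with Yomdin's hyperbolas $xy=\ep$ as the test case.

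The main new ingredients are a preparation theorem with continuous walls (Lemma \ref{walls}) and the class of tempered functions (\S\ref{sec:regular}). This class does not depend on $M$, is stable under composition, and parametrizes the hyperbolas. Its bounded members become $C^M$ after a single substitution.

\section{Preliminary}
The letters $C$ and $c$ denote large and small positive constants, which may change from line to line.

\subsection{Weights and flat functions}
A \emph{weight} is a nondecreasing function $w:[0,\infty)\to[1,\infty)$, and $\cC[w]$ is the class defined by the sequence $k!\,w(k)^k$. We regard $m$ as a weight by linear interpolation. If $m$ is unbounded, then $\cC[m]\subset C^M$.

A weight is \emph{slow} if $w(T^2)\le Cw(T)$. It then grows at most like a power of $\log T$, and $w(T)\le Cw(k)T/k$ for $T\ge k\ge1$. Hence $e^{-T/2}w(T)^k\le(Cw(k))^k$ for all $T\ge0$, and Cauchy's inequalities give the following.

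\begin{lem}\label{cauchy}
Let $w$ be slow. If $\Phi$ is holomorphic and bounded by $Ce^{-T/2}$ on the polydisc of radius $c/w(T)$ about $p$, then $|\rd^\alpha\Phi(p)|\le C'\alpha!\,(C'w(|\alpha|))^{|\alpha|}$, with $C'$ independent of $T$.
\end{lem}

A \emph{scale} is a triple $(w,\lambda,\eta)$ as follows.
\begin{itemize}
\item $w$ and $\lambda$ are slow weights. The weight $\lambda$ is continuous, unbounded and eventually strictly increasing, with inverse $E$.
\item $\eta$ is of class $\cC[w]$ on $(-\infty,2)$, vanishes for $t\le0$, and has $\eta'>0$ on $(0,1]$. Moreover $\eta(t)\le\exp(-E(1/t))$ for small $t>0$.
\end{itemize}
Given a scale, \emph{of class $\cC$} means locally of class $\cC[w\lambda^N]$ for some $N$.

Let $\rho$ be a bounded positive function. A map $F$ is \emph{$\rho$-moderate} if there are $C,N$ such that
\[
|\rd^\alpha F|\le C\,\alpha!\,\big(Cw(k)\lambda(k)^N\rho^{-N}\big)^k\qquad\text{for all }\alpha,\quad k=|\alpha|.
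\]
A slow weight satisfies $w(l)^l\prod_i w(k_i)^{k_i}\le(Cw(k))^k$ whenever $k_1+\dots+k_l=k$ and all $k_i\ge1$. So, by Fa\`a di Bruno's formula, if $F$ is $\rho$-moderate and $G$ is $\rho'$-moderate, then $F\circ G$ is $\min(\rho\circ G,\rho')$-moderate. In particular $\cC$ is stable under composition. It contains the function
\[
\kappa(t)=\frac{\eta(t)}{\eta(t)+\eta(1-t)}\qquad(0\le t\le1),
\]
extended by $0$ to the left and by $1$ to the right. Note that $\kappa'>0$ on $(0,1)$.

We write $F=O^\flat(\rho)$ if, for some $\ep>0$, we have $|F|\le C\exp(-E(\rho^{-\ep}))$ wherever $\rho$ is small. This condition is unchanged when $\rho$ is replaced by $C\rho^c$.

\begin{lem}\label{small}
Let $P$ be a compact convex polytope and $\rho\ge0$ a Lipschitz function on $P$. Suppose that $F$ is $\rho$-moderate and $O^\flat(\rho)$ on $\{\rho>0\}$. Then its extension by zero is of class $\cC$ on $P$.
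\end{lem}

\begin{proof}
We need only estimate at points $p$ where $r=\rho(p)>0$ is small. Put $k_0=E(r^{-\ep/2})$. Since $\lambda$ is slow, $1/r\le k_0$ and $E((2r)^{-\ep})\ge k_0^4$.

If $k=|\alpha|\ge k_0$, then $1/r\le\lambda(k)^{2/\ep}$. The moderate bound is then a bound of class $\cC$, with a larger $N$.

Let $k<k_0$. The polytope contains a full-dimensional parallelepiped with vertex $p$, whose edge vectors can be chosen from a fixed finite list. Compare derivatives with difference quotients of step $\delta=e^{-k_0^2}$ along these edges. This gives
\[
|\rd^\alpha F(p)|\le C^{k+1}\big(\delta^{-k}\sup|F|+\delta\sup|D^{k+1}F|\big),
\]
with suprema over the points of $P$ within distance $Ck\delta$ of $p$. There $r/2\le\rho\le2r$, so the right side is at most
\[
C^{k_0+1}\big(e^{k_0^3-k_0^4}+e^{-k_0^2}k_0^{Ck_0}\big)\le e^{-k_0}\le r^2 .
\]
Thus the required bounds hold. Each derivative is also $O(\rho^2)$, so the extension by zero is smooth.
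\end{proof}

\begin{lem}\label{scale}
Suppose $\sum1/(km(k))<\infty$. There are a scale with $\cC\subset\cC[m]$ and a decreasing analytic diffeomorphism $\beta:(0,1)\to(0,\infty)$ with the following property. For each $\ep>0$ there is $c>0$ such that, for every $t$, the function $\beta$ continues holomorphically to the disc $|z-t|<c/w(\beta(t))$ and satisfies $|\beta(z)-\beta(t)|\le\ep(1+\beta(t))$ there.
\end{lem}

\begin{proof}
Put $T_i=e^{2^i}-1$ for $i\ge0$. By condensation, $\sum2^i/m(T_i)<\infty$. Choose a continuous, strictly increasing, unbounded weight $\lambda$ which grows so slowly that $\lambda(T_{i+1})\le\lambda(T_i)+1$ and
\[
\sum_i2^ia_i<\infty,\qquad\text{where } a_i=e^{\lambda(T_{i+1})}/m(T_i).
\]
Then $\lambda$ is slow. Define
\[
\delta(s)=c_0\sum_ia_i(1+2^{-i}s)^{-2},\qquad w(T)=\frac{\delta(0)}{\delta(\log(1+T))},
\]
with $c_0$ such that $\int_0^\infty\delta=1$. Since $\delta(2s)\ge\delta(s)/4$, the weight $w$ is slow. Since $\delta\ge c_0a_i/9$ on $[2^i,2^{i+1}]$, we have $w\le Cme^{-\lambda}$. Hence $w\lambda^N=O(m)$ for every $N$.

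Let $\Theta(s)=1-\int_0^s\delta$. For $s\ge0$ and complex $\zeta$ with $|\zeta-s|\le1/10$, termwise comparison gives $|\delta(\zeta)-\delta(s)|\le\delta(s)/2$. So $\Theta$ is injective on the disc of radius $\ep\le1/10$ about $s$, and the image contains the disc of radius $\ep\delta(s)/2$ about $\Theta(s)$. Therefore $\beta=\exp(\Theta^{-1})-1$ has the stated property.

By Lemma \ref{cauchy}, $\eta_0(t)=e^{-\beta(t/2)}$ satisfies uniform $\cC[w]$ bounds on $(0,2)$. Cauchy's inequalities also show that it is flat at $0$. Extend it by zero, and put $\eta(t)=\sum_{i\ge1}\ep_i\eta_0(t-1/i)$. If the numbers $\ep_i>0$ decrease fast enough, $(w,\lambda,\eta)$ is a scale.
\end{proof}

For $0<t\le1$ and $T=\exp_j(1/t)$ we have $L_j(T)=t^{-2}\prod_{i=1}^{j-1}\exp_i(1/t)$. Applying the inequality $|e^\zeta-1|\le2|\zeta|$, $|\zeta|\le1$, to one exponential after another, we obtain
\begin{equation}\label{expj}
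|\exp_j(1/z)-T|\le T/4\qquad\text{for } |z-t|<c/L_j(T).
\end{equation}
So $\exp(-\exp_j(1/t))$, extended by zero, is of class $\cC[L_j]$. Until the end of Section 4 we are in one of two cases.
\begin{itemize}
\item[(S)] The structure is $\Ran$, and the scale is that of Lemma \ref{scale}.
\item[(E)] The structure is $\Rexp$, and $j\ge2$ is fixed. The scale is $w=L_j$, $\lambda=\log_j$ (put equal to $1$ below $\exp_j1$), and $\eta(t)=\exp(-\exp_j(1/t))$. Here $\cC\subset\cC[L_{j-1}]$.
\end{itemize}

\subsection{Preparation}
We use freely the standard results of \cite{D}: cell decomposition, triangulation, definable Tietze extensions and neighbourhood retractions. We also use the good directions lemma \cite[Ch.~7, (4.2)]{D}: a nowhere dense definable set has finite fibres in an open dense set of directions.

\begin{thm}[{\bf Preparation theorem} \cite{Pa,LR}; see also \cite{CM}]\label{prep}
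Let finitely many $\Ran$-definable functions be given on a definable subset of $\R^d\times\R$. This set is a finite disjoint union of definable graphs over subsets of $\R^d$ and definable cylinders $\{x\in S,\ a(x)<y<b(x)\}$. On each cylinder there is a definable centre $\theta(x)\ne y$ such that each of the functions is zero or has the form
\begin{equation}\label{prepared}
\pm\mu_0\,U(\mu_1,\dots,\mu_k),\qquad\mu_\nu=\gamma_\nu(x)\,|y-\theta(x)|^{q_\nu}.
\end{equation}
Here $\gamma_\nu>0$ is definable, $q_\nu\in\Q$, the map $(\mu_1,\dots,\mu_k)$ is bounded, and $U$ is analytic and positive near the closure of its image.
\end{thm}

Let $\cU$ be an ultrafilter of definable subsets of $\R^n$. The germs of definable functions along $\cU$ form an ordered field $H$, which is an elementary extension of the structure. By \cite[Cor.~2.15, 4.7]{DMM}, every germ is obtained from the coordinates by field operations, roots, restricted analytic functions and, in case (E), $\exp$ and $\log$. If one member is chosen from each ultrafilter, then by compactness finitely many of the chosen sets cover $\R^n$.

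\begin{lem}\label{radius}
Let $f=(f_i)$ be a finite tuple of definable functions on $\R^n$, $n\ge1$. There are a closed nowhere dense definable set $Z(f)$, a bounded definable tuple $u$, and a definable function $r:\R^n\to[0,1]$, positive and continuous off $Z(f)$, with the following property. On each component $G$ of $\R^n-Z(f)$,
\[
f_i(p+r(p)\xi)=f_i(p)\,V_i(u(p),\xi)\qquad(p\in G,\ |\xi|\le1),
\]
where $V_i$ is analytic and positive near $\overline{u(G)}\times\{|\xi|\le1\}$.
\end{lem}

\begin{proof}
Let $\cU$ contain no nowhere dense set. Call a germ $g$ \emph{expandable} if
\[
g(p+r(p)\xi)=g(p)+\Phi(u(p),\xi)
\]
for $p$ in a member of $\cU$ and $\xi$ in a fixed neighbourhood of $0$. Here $r>0$ and the entries of $u$ are infinitesimal germs, and $\Phi$ is a convergent power series with $\Phi(u,0)=0$.

If $e>0$ is infinitesimal, replacing $r$ by $er$ turns the increment into $\Phi(u,e\xi)=e\Phi_1(u,e,\xi)$. Hence the notion depends only on the germ, and finitely many expandable germs have a common $r$. It also follows that, for small $r$, the increment keeps its form after multiplication by any prescribed germ. So sums and products of expandable germs are expandable, and a nonzero one can be written as $g(p)(1+\Phi)$. Substituting into power series shows that all the other operations listed above preserve expandability. Thus every germ is expandable.

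The required formula therefore holds on a member of $\cU$. By compactness, finitely many such sets cover $\R^n$ up to a nowhere dense set. Make them disjoint, and remove their boundaries and the closure of the set of discontinuities of $r$.
\end{proof}

\section{Proof -- Continuous walls}

We first construct a triangulation on whose open simplices the given functions depend nicely on ratios of affine functions. We then remove the denominators by flattening.

\subsection{Regular functions}\label{sec:regular}
Let $t:W\to\R^d$ be a bounded map on a set $W$. A function on $W$ is \emph{controlled by $t$} if it equals $\Phi\circ t$, where $\Phi$ is analytic near $t(W)$ and $1$-moderate at the points of $t(W)$. This notion is transitive. In case (S) we need a finer one. Put $\br{A}=1+|A|$.

\begin{definition}
Let $A$ be analytic near a set $W\subset(0,\infty)^d$ and bounded below on $W$. It is \emph{tempered} on $W$ if there are $C,c>0$ such that, for every $B\in W$:
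\begin{itemize}
\item[(T1)] $A$ continues holomorphically to the polydisc $|z_i-B_i|<c\br{B_i}$, $1\le i\le d$, and is bounded there by $C\br{A(B)}$;
\item[(T2)] for each $i$ with $\br{A(B)}\le B_i^c$, we have $|\rd_iA|\le C\exp(-B_i^c)$ on this polydisc.
\end{itemize}
\end{definition}

Given $\ep>0$, after decreasing $c$ we get from (T1) the bounds $|A-A(B)|\le\ep\br{A(B)}$ and $|\rd_iA|\le C\br{A(B)}$ on the polydisc. In particular, (T2) has to be checked only for large $B_i$.

\begin{lem}\label{temp}
{\rm (1)} If $A_1,\dots,A_l>0$ are tempered on $W$ and $F$ is tempered on their joint image, then $F(A_1,\dots,A_l)$ is tempered.

{\rm (2)} The function $q_0+\sum q_iB_i$, with $q_1,\dots,q_d\ge0$, is tempered. So is $V(e^{-B_1},\dots,e^{-B_d})$, if $V$ is analytic near the closure of the set of its arguments.

{\rm (3)} In case {\rm (S)}, if $F$ is bounded and tempered, then $F(\beta(t_1),\dots,\beta(t_d))$ is $1$-moderate.
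\end{lem}

\begin{proof}
(1) Condition (T1) follows from the first of the two bounds above. Let $c$ be valid for $F$ and all the $A_k$. Suppose that $B_i$ is large and $\br F\le B_i^{c'}$, where $c'<c^2$, and consider a term $\rd_kF\,\rd_iA_k$ of the chain rule. If $\br{A_k}\le B_i^c$, it is at most $CB_i^{c'}\exp(-B_i^c)$. Otherwise $\br F\le A_k^c$, and it is at most $C\br{A_k}\exp(-A_k^c)$. Both bounds are $O(\exp(-B_i^{c'}))$.

(2) For the affine function, the hypothesis of (T2) forces $q_i=0$ when $B_i$ is large. For the second function, use $|e^{-z_i}-e^{-B_i}|\le Cc$ and $|e^{-z_i}|\le Ce^{-B_i/2}$ on the polydisc.

(3) Fix $t$ and $\alpha\ne0$, and put $B_k=\beta(t_k)$. Freeze the variables with $\alpha_k=0$. Among the others let $B_i$ be the largest, and put $T=B_i^c$. Subtracting from $F$ its restriction to $z_i=B_i$ does not change the derivative $\rd^\alpha$ of the composite. By (T2), the difference is at most $C\br{B_i}e^{-T}\le Ce^{-T/2}$. By Lemma \ref{scale}, this bound holds on a polydisc about $t$ of radius $c'/w(B_i)\ge c''/w(T)$. Apply Lemma \ref{cauchy}.
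\end{proof}

The next function parametrizes the hyperbolas, in logarithmic coordinates.

\begin{lem}\label{hyp}
There is a continuous function $\Psi:(0,\infty]\times[0,\infty]\to[0,\infty]$ with
\[
\Psi(A,0)=0,\qquad\Psi(A,\infty)=A,\qquad\Psi(\infty,B)=B,
\]
such that on $(0,\infty)^2$ we have $\rd_B\Psi>0$ and both $\Psi$ and $2A-\Psi$ are tempered.
\end{lem}

\begin{proof}
Put $J(z)=\int_0^z(1+e^{a\zeta-1/\zeta})^{-1}d\zeta$, with $a>0$ chosen so that $J(\infty)=1$. On a narrow sector about the positive axis, $J$ is holomorphic and
\[
|J'(z)|\le Ce^{-c|z|},\qquad|J(z)-z|\le C|z|e^{-c/|z|}.
\]
Define
\[
\Psi(A,B)=A\,\frac{J\big(\frac{B+1}{A+1}\big)-J\big(\frac1{A+1}\big)}{1-J\big(\frac1{A+1}\big)}.
\]
The denominator is bounded away from zero on the polydiscs of (T1). The value $\Psi(A,B)$ is comparable to $A\min(1,B/\br A)$, so $\br\Psi$ is comparable to $\min(\br A,\br B)$. The bound on $J'$ then gives (T1).

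If $B$ is large and $\br\Psi\le\sqrt B$, then $\br A\le C\sqrt B$. Hence $\rd_B\Psi=O(e^{-c\sqrt B})$ on the polydisc.

If $A$ is large and $\br\Psi\le\sqrt A$, then $\br B\le C\sqrt A$. Replacing $J(z)$ by $z$ in the formula gives exactly $B$, so $\Psi-B=O(e^{-c\sqrt A})$. By Cauchy's inequality, $\rd_A\Psi$ satisfies the same bound. This proves (T2).

The function $2A-\Psi$ is comparable to $A$, so for it only the estimate on $\rd_B\Psi$ is needed. The boundary values and the continuity follow from the same estimates.
\end{proof}

\begin{definition}
Let $t:W\to(0,1)^d$. In case (E), a function on $W$ is \emph{$t$-regular} if it is controlled by $t$. In case (S), it is \emph{$t$-regular} if it is zero or equals $\pm\exp(-A(\beta(t_1),\dots,\beta(t_d)))$, with $A$ tempered on the set of its arguments.
\end{definition}

By Lemma \ref{temp}, a $t$-regular function is controlled by $t$ in both cases.

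\subsection{Bands}
Let $f$ be a finite tuple of bounded definable functions of $(x,y)\in\R^{n-1}\times\R$. A \emph{band} over a definable set $D\subset\R^{n-1}$ is a set
\[
[a,b]=\{x\in D,\ a(x)\le y\le b(x)\},
\]
where the \emph{walls} $a\le b$ are continuous and definable. It is \emph{degenerate} at the points where $a=b$. To \emph{cut} it is to insert finitely many further walls. To \emph{clamp} a function $e$ is to replace it by $\max(a,\min(e,b))$.

\begin{definition}
A band $[a,b]$ is \emph{good} for $f$ if the set $\{a<b\}$ has a finite definable partition with the following property.
\begin{itemize}
\item[(S)] There is a definable function $\theta\notin(a,b)$, continuous on all of $\{a<b\}$, such that over each piece every entry of $f$ is zero or of the form \eqref{prepared} for $a<y<b$.
\item[(E)] There is a continuous definable function $\psi$ on $\{a<b\}\times[0,1]$, with $\psi(x,0)=a(x)$, $\psi(x,1)=b(x)$ and $\rd_t\psi>0$ for $0<t<1$. Over each piece, $f(x,\psi(x,t))$ is controlled for $0<t<1$ by $(g(x),t)$, for some bounded definable tuple $g$.
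\end{itemize}
\end{definition}

Goodness passes to every band $[a',b']$ whose nondegenerate fibres lie in $[a,b]$. In case (S), keep $\theta$. In case (E), use $\psi(x,(1-t)t_0(x)+t\,t_1(x))$, where $t_0$ and $t_1$ are the parameters of $a'$ and $b'$.

\begin{lem}\label{generic}
Given a band over a compact set $D$, there is a closed definable set $D'\subset D$, empty or of smaller dimension, such that over $D-D'$ the band can be cut into good bands.
\end{lem}

In case (S) this follows from Theorem \ref{prep} and cell decomposition. We take for $D'$ the union of the lower-dimensional cells of the base and the frontiers of all its cells. Case (E) is proved in Section 4. We now remove the exceptional set $D'$.

\begin{lem}[{\bf Continuous walls}]\label{walls}
Given $f$, there is a closed nowhere dense definable set $Z\subset\R^n$ with the following property. In any orthonormal coordinates $(x,y)$ in which $Z$ has finite fibres over the $x$-space, every band over a compact set can be cut into bands good for $f$.
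\end{lem}

\begin{proof}
Put $f^{[0]}=f$ and $f^{[i+1]}=(f^{[i]},u,r)$, where $u$ and $r$ are given by Lemma \ref{radius} for $f^{[i]}$. Let $Z=\bigcup_{i<n}Z(f^{[i]})$.

The part of $Z$ in the band lies in finitely many continuous graphs. Indeed, triangulate the base so that over each open simplex this part is a union of continuous graphs. At a boundary point of the simplex, the limit values of such a graph form a connected finite set, hence a point. So the graph extends to the closed simplex, and then to the base by Tietze's theorem. After clamping and sorting these functions, we may assume that the open fibres of $[a,b]$ avoid $Z$.

For such bands we prove, by induction on $\dim D$, that there is a cut good for $f^{[i]}$ whenever $\dim D\le n-1-i$. Take $D'$ from Lemma \ref{generic} for $f^{[i]}$; we may assume $D'\ne\emptyset$. By induction there is a cut $a=c_0\le\dots\le c_l=b$ over $D'$ which is good for $f^{[i+1]}$.

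\smallskip\noindent
(1) \emph{A margin.} Let $\pi:N\to D'$ be a definable retraction of a compact neighbourhood of $D'$ in $D$, and let $h=\max(b-a)$. Put $\gamma(t)=t$ in case (S) and $\gamma=\eta$ in case (E). For $\ep>0$, the function $r$ has a positive lower bound on the compact set
\[
P_\ep=\{x\in D',\ a(x)+\ep\le y\le b(x)-\ep\}.
\]
Hence there is $d(\ep)>0$ such that $\dist(x,D')\le d(\ep)$ implies that $x$ is interior to $N$ and that
\begin{equation}\label{margin}
a(x)\le y\le b(x),\quad|x-\pi x|\le\gamma(r(\pi x,y))\qquad\text{if }(\pi x,y)\in P_\ep .
\end{equation}
We need this only for $\ep\le h$. So, by the monotonicity theorem, we can take $d$ to be a definable homeomorphism of $[0,\infty)$. Put $\ep(x)=d^{-1}(\dist(x,D'))$.

\smallskip\noindent
(2) \emph{The cut.} Extend the $c_k\circ\pi$ to continuous definable functions $\tilde c_k$ on $D$ with $0\le\tilde c_k-\tilde c_{k-1}\le h$. Shorten each interval $[\tilde c_{k-1}(x),\tilde c_k(x)]$ by $\ep(x)$ at both ends, stopping at its midpoint, and clamp the ends into $[a,b]$. This gives consecutive bands $J_1,\dots,J_l$. Wherever $J_k$ is nondegenerate we have $x\in N$, and by \eqref{margin} its fibre is
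\[
[c_{k-1}(\pi x)+\ep(x),\ c_k(\pi x)-\ep(x)].
\]

The $l+1$ remaining gaps are degenerate over $D'$. Clamp into each gap the walls given by Lemma \ref{generic} over $D-D'$. They then extend continuously over $D'$, by squeezing. The resulting bands are good, since their nondegenerate fibres lie in good bands.

\smallskip\noindent
(3) \emph{Each $J_k$ is good.} By the choice of the $c_k$, the band $J_k$ is good for the tuple $f^{[i+1]}(\pi x,y)$. On its open fibres, Lemma \ref{radius} and \eqref{margin} give, entry by entry,
\[
f^{[i]}(x,y)=f^{[i]}(\pi x,y)\,V(u(\pi x,y),\xi),\qquad\xi=\frac{(x-\pi x,\,0)}{r(\pi x,y)},\quad|\xi|\le1 .
\]
The component $G$ containing $(\pi x,y)$ depends only on $x$. So $V$ is fixed after a finite definable partition of the base.

In case (S), the entries of $u(\pi x,y)$ and of $\xi$ are bounded, and piecewise zero or of the form \eqref{prepared}. Hence $V(u,\xi)$ is a unit of the kind allowed in \eqref{prepared}.

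In case (E), it suffices to control $\xi$ where $x\ne\pi x$. Write $|x-\pi x|=\eta(s(x))$, so that $0<s\le r\le1$. Then $\xi$ is $\eta(s)/r$ times a unit vector depending only on $x$. The function $\eta(s)/r$ is $1$-moderate on $\{0<s\le r\le1\}$. This follows from \eqref{expj} and Lemma \ref{cauchy} with $T=\exp_j(1/s)$, because $e^{-3T/4}/s\le Ce^{-T/2}$.
\end{proof}

\begin{lem}\label{arcs}
A good band over $D$ can be cut into at most two bands $[a,b]$, each having a continuous function $\psi$ on $D\times[0,1]$ and a bounded definable tuple $g$ on $D$ with the following properties.
\begin{enumerate}
\item $\psi(x,\cdot)$ maps $[0,1]$ onto $[a(x),b(x)]$. If $a(x)<b(x)$, its derivative has no zero in $(0,1)$.
\item Let $W$ be connected and $t:W\to(0,1)^d$ continuous. If $h:W\to\{a<b\}$ is such that $g\circ h$ is $t$-regular, then $f(h(p),\psi(h(p),t'))$ is $(t,t')$-regular on $W\times(0,1)$.
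\end{enumerate}
\end{lem}

\begin{proof}
It suffices to define $\psi$ where $a<b$, since it then extends by squeezing. We include in $g$ the characteristic functions of the pieces. Regular functions are continuous, so $h(W)$ lies in one piece. In case (E) the lemma now follows from the definition.

In case (S), let $z_0<z_1$ be the extreme values of $z=|y-\theta|$ on a fibre, and put $A=\frac12\log(z_1/z_0)\in(0,\infty]$. Cut the band at $z=\sqrt{z_0z_1}$. Define $\psi$ on the two halves by
\[
z=z_1e^{-\Psi}\quad\text{and}\quad z=z_0e^{\Psi},\qquad\Psi=\Psi(A,\beta(t')).
\]
The second half is degenerate where $z_0=0$. Property (1) and continuity follow from Lemma \ref{hyp}.

As $f$ is bounded, all the monomials $\mu_\nu$ in \eqref{prepared} are bounded. So each equals $\gamma(x)(z/z_1)^q$ or $\gamma(x)(z_0/z)^q$, with $q\ge0$ and $\gamma$ bounded; only the first form is needed if $z_0=0$. On either half, each monomial is therefore
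\[
\gamma(x)e^{-q\Psi}\qquad\text{or}\qquad\gamma(x)e^{-q(2A-\Psi)}.
\]
Include in $g$ these functions $\gamma$ and the function $z_0/z_1$. Then each $-\log\gamma\circ h$ is tempered in the variables $\beta(t_i)$, and $A\circ h$ is tempered or identically $\infty$. By Lemmas \ref{temp} and \ref{hyp}, each $-\log\mu_\nu$ is tempered. By Lemma \ref{temp} again, so is $-\log\mu_0-\log U(\mu_1,\dots,\mu_k)$.
\end{proof}

\subsection{Induction on the dimension}
A \emph{prism} is a full-dimensional subset of $\R^n$ which is a compact convex polytope, or the product of a line and such a polytope. A \emph{ratio map} on an open simplex is a tuple $(\ell_i/\ell_i')$, where $\ell_i,\ell_i'$ are affine and $0<\ell_i<\ell_i'$ on the simplex.

\begin{prop}\label{induction}
Let $Q\subset\R^n$ be a prism. Let $\cF$ be a countable family of bounded definable functions on $Q$, whose supports are compact and locally finite. Then $Q$ has a triangulation $(K,h)$, with $|K|$ closed in $\R^n$, such that on each open simplex:
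\begin{itemize}
\item $h$ is an analytic immersion;
\item there is a ratio map $t$ for which all $f\circ h$, $f\in\cF$, are $t$-regular.
\end{itemize}
In case {\rm (E)}, $h$ is definable on each closed simplex.
\end{prop}

\begin{proof}
We use induction on $n$, the case $n=0$ being trivial. Extend the functions by zero to $\R^n$. Add to $\cF$ the products of the coordinates with a piecewise linear partition of unity having compact supports. The analyticity of $h$ will then follow from regularity.

If $Q=\R$, divide it into unit intervals, regarded as bands over a point. Apply Lemmas \ref{walls} and \ref{arcs}, and put the parametrizations end to end.

Otherwise, the good directions lemma and Baire's theorem give orthonormal coordinates in which Lemma \ref{walls} applies to every finite subfamily of $\cF$, and in which $Q$ projects properly to the $x$-space. The image $Q'$ is a prism, and $Q$ is a band $[a,b]$ over it.

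Let $\rho_1,\rho_2,\dots$ be a piecewise linear partition of unity on $Q'$, with compact and locally finite supports. The walls $a+(\rho_1+\dots+\rho_i)(b-a)$ divide $Q$ into bands. Each is degenerate outside a compact polyhedron, over which only finitely many members of $\cF$ are nonzero. Applying Lemmas \ref{walls} and \ref{arcs} to each, we obtain walls $a=c_0\le c_1\le\cdots$, locally equal to $b$ from some index on, and data $\psi_k,g_k$ for the bands $[c_{k-1},c_k]$.

Let $1_k$ be the characteristic function of $\{c_{k-1}<c_k\}$. Apply the induction hypothesis to $Q'$ and the functions
\[
1_k,\qquad1_k\,g_k,\qquad1_k\,f(x,c_k(x)),\qquad f(x,a(x))\qquad(f\in\cF).
\]
Let $(K',h')$ be the resulting triangulation, subdivided barycentrically. The closed set $h'^{-1}\{c_{k-1}=c_k\}$ is then a full subcomplex. Let $d_k$ be the simplexwise affine function equal to $0$ at its vertices and to $1$ at all other vertices. It vanishes exactly on that subcomplex.

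Put $y_0=0$ and $y_k=d_1+\dots+d_k$. On the polyhedron $\{p\in|K'|,\ 0\le y\le\sum_kd_k(p)\}$, define
\begin{align*}
h(p,y_k(p))&=\big(h'(p),\,c_k(h'(p))\big),\\
h(p,y)&=\big(h'(p),\,\psi_k(h'(p),t')\big)\qquad(y_{k-1}(p)<y<y_k(p)).
\end{align*}
Here $t'$ is $(y-y_{k-1})/d_k$ or $(y_k-y)/d_k$, according as $\psi_k$ increases or decreases; this choice is locally constant. The map $h$ is a proper bijection onto $Q$. It is continuous, by squeezing at the points where $d_k=0$. So it is a homeomorphism.

The graphs and strips over the open simplices of $K'$ form a locally finite complex of convex cells. On each cell the functions $f\circ h$ are regular for a ratio map, by the induction hypothesis and Lemma \ref{arcs}(2). By Lemma \ref{arcs}(1) and its triangular form, $h$ is an immersion on each cell. Any simplicial subdivision $K$ of this complex is as required.
\end{proof}

\subsection{Panel beating}
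Borrowing the term from \cite{OS}, we call a homeomorphism of $|K|$ a \emph{panel beating} if it restricts to a $C^\infty$ diffeomorphism of each open simplex. Those constructed below are definable on each simplex in case (E). Let $K$ be as in Proposition \ref{induction}. It is of pure dimension $n$, since $|K|$ is homeomorphic to $Q$.

\begin{lem}\label{beat1}
Let $F:|K|\to\R^p$ be continuous, and controlled by a ratio map on each open $n$-simplex. There is a panel beating $\chi$ of the barycentric subdivision such that $F\circ\chi$ is of class $\cC$ on each of its closed simplices.
\end{lem}

\begin{proof}
Consider a simplex $[v_0,\dots,v_n]$ of the subdivision, where $v_i$ is the barycentre of an $i$-simplex. Parametrize it by the cube $[0,1]^n$:
\[
q(s)=\sum_{i=0}^n(u_i-u_{i+1})v_i,\qquad u_0=1,\quad u_i=s_1\cdots s_i,\quad u_{n+1}=0 .
\]
The only identifications are that $s_i=0$ makes the later coordinates irrelevant.

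Let $\ell/\ell'$ be one of the ratios, and let $k$ be the first index with $\ell'(v_k)>0$. Then $\ell'(v_i)>0$ for $i\ge k$, while $\ell(v_i)=\ell'(v_i)=0$ for $i<k$. Hence $\ell\circ q/u_k$ and $\ell'\circ q/u_k$ are polynomials, and the latter is positive on the closed cube. So the ratios are analytic on the closed cube, and $\tilde F=F\circ q$ is of class $\cC$ there.

Define $\chi(q(s))=q(\kappa(s_1),\dots,\kappa(s_n))$. An open face is described by fixing some coordinates at $0$ or $1$ and letting the remaining relevant ones range over $(0,1)$. Thus $\chi$ is a diffeomorphism of each open face. The definitions agree on common faces, because the numbering of the vertices is intrinsic. So $\chi$ is a panel beating.

Now $F\circ\chi\circ q=\tilde F(0)+\sum_{i=1}^n G_i$, where
\[
G_i=\tilde F(\kappa(s_1),\dots,\kappa(s_i),0,\dots,0)-\tilde F(\kappa(s_1),\dots,\kappa(s_{i-1}),0,\dots,0).
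\]
The $u_k$ are affine on the simplex, and $s_k=u_k/u_{k-1}$. So $G_i$ is $u_i$-moderate on the simplex. It vanishes as soon as one of $s_1,\dots,s_i$ does, and $\tilde F$ is Lipschitz. Therefore
\[
|G_i|\le C\min_{k\le i}\kappa(s_k)\le C\kappa(u_i^{1/i})=O^\flat(u_i),
\]
and Lemma \ref{small} applies.
\end{proof}

\begin{lem}\label{beat2}
If $F:|K|\to\R^p$ is of class $\cC$ on each closed simplex, there is a panel beating $\chi$ such that $F\circ\chi$ is of class $\cC$ on the interior of $|K|$.
\end{lem}

\begin{proof}
For a simplex $\tau$, consider the following condition.
\begin{itemize}
\item[$(N_\tau)$] $F(p)-F(q)=O^\flat(r)$ for all $p,q\in|K|$ within distance $r$ of $\tau$ such that $p-q$ is orthogonal to $\tau$.
\end{itemize}
Suppose it holds for all proper faces of $\tau$. We construct a panel beating $\chi_\tau$ such that $F\circ\chi_\tau$ is still of class $\cC$ on each simplex, satisfies $(N_\tau)$, and retains every valid condition $(N_{\tau'})$ with $\tau'\not\supset\tau$.

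Use coordinates $(x,u)$, with $x$ along $\tau$ and $u$ normal to it. Let $\delta(x)$ be a small constant times the product of the barycentric coordinates of $x$. Let $\rho=\dist(\cdot,\rd\tau)$, or $\rho=1$ if $\tau$ is a vertex. On the tube $\{x\in\operatorname{Int}\tau,\ |u|\le\delta(x)\}$ we have
\begin{equation}\label{tube}
\delta\ge c\rho^{n+1},\qquad\dist(\cdot,\tau')\ge c\rho\quad(\tau'\not\supset\tau).
\end{equation}
Indeed, the second inequality holds on $\tau$, and it persists on the tube if the constant in $\delta$ is small. Thus the tube meets only simplices containing $\tau$. Consequently a punctured radius of the tube which meets an open simplex lies in it. So
\[
\chi_\tau(x,u)=\big(x,\ \kappa(|u|^2/\delta(x)^2)\,u\big),
\]
extended by the identity, is a panel beating. By \eqref{tube} it is $\rho$-moderate on each simplex.

The difference $G=F\circ\chi_\tau-F$ is supported in the closure of the tube. It is $O^\flat(\rho)$, by the condition for a nearest proper face of $\tau$. By Lemma \ref{small}, it is of class $\cC$ on each simplex. By \eqref{tube}, it is $O^\flat(\dist(\cdot,\tau'))$ for $\tau'\not\supset\tau$, so the conditions $(N_{\tau'})$ are retained.

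To check $(N_\tau)$, let $x$ be the common projection of $p$ and $q$. If $x\in\tau$ and $\delta(x)\ge\sqrt r$, then $\chi_\tau p$ and $\chi_\tau q$ are within $\kappa(r)$ of $x$, and we use that $F$ is Lipschitz on simplices. Otherwise both are within $Cr^c$ of one proper face of $\tau$, and we use the condition for that face.

Now enumerate the simplices of dimension less than $n$ so that each comes after its faces, and perform these modifications in turn. Each simplex is affected only finitely often, so the composite is a panel beating $\chi$, and $F\circ\chi$ satisfies all these conditions $(N_\tau)$. Along an $(n-1)$-simplex, all derivatives involving the normal direction therefore vanish from both sides. Hence the derivatives of $F\circ\chi$ on adjacent $n$-simplices agree on their common face. The $n$-simplices containing an interior point of $|K|$ are connected through such faces containing that point. So all derivatives glue continuously on the interior, which proves the lemma.
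\end{proof}

\subsection{Proof of $(1)\Rightarrow(2)$ in Theorems \ref{main} and \ref{main2}}
Work in case (S), respectively in case (E) with $j$ increased by one. Then $\cC\subset C^M$.

If $X$ is compact, let $e$ be its inclusion into the interior of a cube $Q$. Otherwise choose an open set $\Omega$ in which $X$ is closed, and a proper piecewise linear function $\tau:\Omega\to\R$. The locally Lipschitz map $e(x)=(\tau(x),x/(1+|x|))$ embeds $X$ as a closed subset of $Q=\R\times[-1,1]^n$, contained in the interior.

Extend $({\rm id},\varphi)\circ e^{-1}$ to a continuous locally definable map $F$ on $Q$. Take a piecewise linear partition of unity $(\rho_i)$ on $Q$, with compact and locally finite supports $Q_i$. Apply Proposition \ref{induction} to the entries of the maps $\rho_iF$ and to the characteristic functions of the sets $e(X)\cap Q_i$ and $e(A)\cap Q_i$, $A\in\mathcal A$. These characteristic functions become continuous, hence constant, on the open simplices. So $h^{-1}(e(X))$ is a subcomplex, and each $h^{-1}(e(A))$ is a union of open simplices. By invariance of domain, the subcomplex lies in the interior of $|K|$.

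Lemmas \ref{beat1} and \ref{beat2} give a panel beating $\chi$ of the barycentric subdivision such that $F\circ h\circ\chi$ is of class $\cC$ on that interior. Put $f=e^{-1}\circ h\circ\chi$ on the subcomplex. Then $(f,\varphi\circ f)$ has the required extension. On each open simplex $e\circ f$ is an immersion; since $e$ is locally Lipschitz, so is $f$. \qed

\section{The exponential case}

We prove Lemma \ref{generic} in case (E). The argument is close in spirit to the valuation theory of \cite{DMM} and to the logarithmic-exponential preparation theorems of \cite{LR,DS,BCN}. What we need in addition is the exact size of the complex neighbourhoods.

Fix an ultrafilter $\cU$ on the $(x,y)$-space. Let $R\subset H$ be the field of germs depending on $x$ only, and assume $y\notin R$. Write $a\preceq b$ if $|a|\le C|b|$, with the usual meanings of $\prec$ and $\asymp$, and let $v$ be the corresponding valuation. For a subfield $F$, let $F\br z$ be the closure of $F\cup\{z\}$ under $\Ran$-definable functions. All the fields below are closed under these functions.

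By Theorem \ref{prep}, finitely many nonzero elements of $F\br z$ can be written in the form \eqref{prepared}, with $z$ in place of $y$ and with $\theta,\gamma_\nu\in F$. This has two consequences.
\begin{itemize}
\item The $\Q$-vector space $v(F\br z)/v(F)$ has dimension at most one. If it is nonzero, then $v(z-\theta)\notin v(F)$ for some $\theta\in F$.
\item If $v(z)\notin v(F)$, we may take $\theta=0$, by factoring the larger term out of $z-\theta$.
\end{itemize}

\subsection{Towers}
Consider fields $F_0\subset\dots\subset F_l=F$, where $F_i=F_{i-1}\br{z_i}$, $z_i>0$ and $v(z_i)\notin v(F_{i-1})$. We call $F$ a \emph{tower} in either of two cases.
\begin{itemize}
\item[(I)] $F_0=R\br z$ with $z\notin R$, $v(F_0)=v(R)$, and $\log z_i\in F_{i-1}$ for all $i$. We then put $Y=0$.
\item[(II)] $F_0=R$, $l\ge1$, $\log z_i\in F_{i-1}$ for $i\ge2$, and $Y=\log z_1$ satisfies $v(Y)\notin v(R)$.
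\end{itemize}
In both cases $F_0$ is closed under $\log$. The \emph{monomials} of $F_i$ are the elements $\gamma z_i^q$ with $0<\gamma\in F_{i-1}$ and $q\in\Q$. By induction and \eqref{prepared}, their logarithms lie in $F_{i-1}+\Q Y$, and the logarithms of all positive elements of $F_i$ lie in $F_i+\Q Y$.

\begin{lem}\label{tower}
In a tower of type {\rm (II)}, $v(Y)\notin v(F)$. Every finite subset of $H$ lies in a tower.
\end{lem}

\begin{proof}
Note that $Y\succ1$. We show by induction on $i$ that $\log\mu\succeq Y$ for every positive $\mu\in F_i$ with $v(\mu)\notin v(R)$. This gives the first assertion, because $\log|Y|\prec Y$.

For $i=0$ there is nothing to prove. For $i\ge1$ we may assume that $\mu$ is a monomial, so $\log\mu=A+qY$ with $A\in F_{i-1}$. If $A\notin R$, there is $\theta\in R$ with $v(A-\theta)\notin v(R)$. Indeed, $v(F_{i-1})/v(R)$ has dimension $i-1$, whereas by the exchange property $F_{i-1}$ is generated over $R\br A$ by $i-2$ elements.

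If this $A-\theta$ is unbounded, the induction hypothesis gives $A\succeq A-\theta\succ Y$, and so $\log\mu\succ Y$. In all other cases $\log\mu=\theta+qY+O(1)$ with $\theta\in R$. Then $q\ne0$, since $v(\mu)\notin v(R)$. As $v(Y)\notin v(R)$, it follows that $\log\mu\succeq Y$.

For the second assertion, consider first a chain satisfying (II) except possibly for the condition on $v(Y)$. Such a chain lies in a tower. If $v(R\br Y)=v(R)$, replacing $F_0$ by $R\br Y$ gives type (I). Otherwise $v(Y-\theta)\notin v(R)$ for some $\theta\in R$, and replacing $z_1$ by $z_1e^{-\theta}$ gives type (II).

It follows that $R\br y$ lies in a tower. It also follows that every tower $F$ lies in a tower $F'$ containing the logarithms of its positive elements. For type (I) take $F'=F$. For type (II) use the chain generated by $|Y|,z_1,\dots,z_l$, whose valuations are independent by the first assertion.

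Finally let $A\in F$. If $v(e^A)\notin v(F)$, then $F\br{e^A}$ is a tower. Otherwise $e^A\asymp\mu$ for some positive $\mu\in F$, and $e^A=\mu\exp(A-\log\mu)\in F'$, the exponent being bounded. Induction on terms completes the proof.
\end{proof}

\subsection{Estimates}
\begin{lem}\label{control}
Finitely many bounded germs in $H$ are controlled, on a member of $\cU$, by a tuple $(g,s)$, where $g$ consists of bounded germs in $R$ and $s$ is a single bounded germ.
\end{lem}

\begin{proof}
Put the germs in a tower. Call \emph{basic} the bounded elements of $F_0$ and, in type (II), the germ $s=1/\log_j|Y|$. It suffices to show that the bounded elements of $F$ are controlled by basic germs. This is clear for type (II). In type (I), prepare the finitely many basic germs involved, and write $|z-\theta|=\gamma s$ with $\gamma\in R$ and $s\asymp1$. They become analytic functions, near a compact set, of $s$ and of bounded germs in $R$.

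For positive germs $\delta\le1$ and $S$, let $\cH(\delta,S)$ be the set of germs $\Phi(u)$ of the following kind. The tuple $u$ is basic. For all $p$ in some member of $\cU$, the analytic function $\Phi$ continues holomorphically to the polydisc of radius $c\delta(p)$ about $u(p)$, and is bounded there by $CS(p)$. By the Schwarz lemma, shrinking the radius by a factor $\ep\le1/2$ reduces the variation of $\Phi$ to $O(\ep S)$. We prove the following by induction on $i$.

\smallskip\noindent
$(*)_i$ \emph{If $T\succ1$ is positive, $A\in F_i+\Q Y$ and $A\preceq T$, then there is $A'\in\cH(1/w(T),1+|A|)$ such that $A-A'\in F_i$ and $A-A'\preceq1/T$.}
\smallskip

By Lemma \ref{tower} there is no cancellation between $F_i$ and $\Q Y$, so the two summands can be treated separately. An element $A$ of $F_0\cup\{Y\}$ is either basic or equal to $\pm\exp_j(1/u)$ with $u$ basic. By \eqref{expj} we can then take $A'=A$.

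Now let $i\ge1$ and $A=\pm\mu_0U(\mu_1,\dots,\mu_k)\in F_i$. We approximate each of these monomials $\mu$ by a germ $\mu'$. If $\mu\le T^{-2}$, put $\mu'=0$. Otherwise $\log\mu\preceq\log T$. Apply $(*)_{i-1}$ to $\log\mu$ with $\log T$ in place of $T$, and then to the remainder with $T^2$ in place of $T$. This gives $\log\mu=B+b+e$, where
\[
B\in\cH(1/w(\log T),\log T),\quad b\in\cH(1/w(T),1),\quad e\in F_{i-1},\quad e\preceq T^{-2}.
\]
The weight $w=L_j$ satisfies
\[
\log T\cdot w(\log T)\le w(T)\qquad\text{for large }T.
\]
Hence $B+b$ varies by at most $1$ on polydiscs of radius $c/w(T)$. So $\mu'=e^{B+b}=\mu e^{-e}$ belongs to $F_i$ and to $\cH(1/w(T),\mu)$. The germ $A'=\pm\mu_0'U(\mu_1',\dots,\mu_k')$ lies in $F_i$ and in $\cH(1/w(T),1+|A|)$, and $A-A'\preceq(1+|A|)T^{-2}$. This proves $(*)_i$.

We finish by a second induction on $i$. By \eqref{prepared}, it suffices to control a bounded monomial $\mu=e^A$ of $F_i$, where $A\in F_{i-1}+\Q Y$. If $A$ is bounded, it lies in $F_{i-1}$ and is controlled. Otherwise apply $(*)_{i-1}$ with $T=-A$. The factor $e^{A-A'}$ is controlled by the induction hypothesis. The factor $e^{A'}$ is bounded by $e^{-T/2}$ on polydiscs of radius $c/w(T)$, so it is controlled by Lemma \ref{cauchy}.
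\end{proof}

\begin{proof}[Proof of Lemma \ref{generic} in case {\rm (E)}]
Apply Lemma \ref{control} to $(y,f)$ and use compactness. The band is covered by finitely many graphs over the $x$-space and finitely many sets on which $(y,f)$ is controlled by a tuple $(g(x),s(x,y))$. Take a compatible cell decomposition on whose cells the functions $s$ are $C^1$.

On a cell with interval fibres, the identity $y=\Phi(g(x),s)$ shows that $\rd_ys\ne0$. Let $s_0(x)$ and $s_1(x)$ be the limits of $s$ at the lower and upper ends of the fibre. Define $\psi$ by $s(x,\psi(x,t))=(1-t)s_0(x)+ts_1(x)$. Then $f(x,\psi(x,t))$ is controlled by $(g,s_0,s_1,t)$. Refine the decomposition of the base so that $s_0$ and $s_1$ are continuous, and choose $D'$ as in case (S).
\end{proof}

\section{Sharpness}

In both theorems $(2)\Rightarrow(3)$ is obvious, and it remains to prove $(3)\Rightarrow(1)$. Each equation of $X_0$ has its own role: the first forces a flat function, and the second improves its estimates. Both arguments use that the projective Fermat quartic $\Gamma$ has genus three.

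\subsection{A flat function}
\begin{lem}\label{flat}
Let $(K,f)$ be a triangulation of $X_0$ which is $C^\infty$ on each closed simplex. There is a segment in a simplex along which $z\circ f$ is flat at one end and positive elsewhere.
\end{lem}

\begin{proof}
The set $X_0$ is a closed disc. The arcs $\{x=0\}$ and $\{y=0\}$ lie on its boundary, and meet at the only point where $z=0$. Subdivide $K$ so that this point corresponds to a vertex $p$. The triangles at $p$ form a chain, whose first and last edges are mapped into the two arcs.

Suppose that $z\circ f$ is flat at $p$ along no edge. Then $[x:y:z]\circ f$ has a limit in $\Gamma$ at $p$ along each edge.

On a triangle at $p$, the Taylor series of $(x,y,z)\circ f$ define a rational map from $\operatorname{Spec}\mathbb C[[u_1,u_2]]$ to $\Gamma$. It becomes a morphism after finitely many point blow-ups. The fibre over the closed point is a point or a connected union of projective lines, so it is mapped to a single point of $\Gamma$. The formal arcs given by the two edges lift to the blow-up. Hence the limits along these two edges coincide.

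Thus all edges at $p$ give the same limit. But the first and last edges give $[0:1:1]$ and $[1:0:1]$, a contradiction.
\end{proof}

\begin{lem}\label{improve}
A $C^M$ map $\gamma=(z,v):[0,1]\to\R^2$ with $z^4+v^4=1$ is of class $\cC[m]$.
\end{lem}

\begin{proof}
Put $\mu_i=\max\{1,(M_i/i!)^{1/i}\}$. There is $C_0\ge1$ with $|\gamma^{(i)}|\le i!\,(C_0\mu_i)^i$ for $i\ge1$. Fix $s\in[0,1]$, $i\ge1$ and a small absolute constant $\ep$. Put $r=\pm\ep/(C_0\mu_i)$, with the sign chosen so that $s+r\in[0,1]$.

Let $P=(P_1,P_2)$ be the Taylor polynomial of degree less than $i$ of $\zeta\mapsto\gamma(s+r\zeta)$. On $[0,1]$ it differs from this map by at most $\ep^i$, so $|P_1^4+P_2^4-1|\le30\ep^i$ there. By Bernstein's growth inequality, the same polynomial is at most $30\cdot7^{4i}\ep^i\le1/2$ in modulus on the unit disc.

Therefore $P/(P_1^4+P_2^4)^{1/4}$ maps the unit disc holomorphically into $\Gamma$, and it sends $0$ into the compact real locus of the affine part. By the Schwarz--Pick lemma it does not increase hyperbolic distances. Hence $|P|\le C$ on $|\zeta|\le c$, with absolute constants. Cauchy's inequalities give $|\gamma^{(k)}(s)|\le Ck!\,(CC_0\mu_i)^k$ for $k<i$, and the case $k=i$ holds by assumption. Take the infimum over $i\ge k$.
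\end{proof}

\subsection{Proof of $(3)\Rightarrow(1)$}
The two lemmas give a function $\phi$ of class $\cC[m]$ on $[0,1]$, flat at $0$ and positive elsewhere. Extend it by zero to the left. Since $km(k)$ is increasing, the Denjoy--Carleman theorem \cite[Thm.~1.3.8]{H} gives $\sum1/(km(k))<\infty$. This completes the proof of Theorem \ref{main}.

In Theorem \ref{main2}, $\phi$ is moreover definable, hence increasing near $0$. For large $T$, define $t(T)$ near $0$ by $\phi(t(T))=e^{-T}$. Let $k$ be large, and let $P$ be the Taylor polynomial of $\phi$ at $t(k)$ of degree less than $k$. For $r=c/m(k)$ we have $|\phi-P|\le Ce^{-3k}$ on $[t(k)-r,t(k)]$.

Suppose that $t(3k)\ge t(k)-r/4$. Then $|P|\le Ce^{-3k}$ on $[t(k)-r,t(k)-r/4]$. Chebyshev's growth inequality gives $e^{-k}=P(t(k))\le C3^ke^{-3k}$, which is false for large $k$. Hence
\[
t(k)-t(3k)\ge c/m(k).
\]

Every function of one variable definable in $\Rexp$ is eventually bounded by some $\exp_j$ \cite[\S9]{DM}. Applied to $-\log\phi(1/\cdot)$, this gives $t(T)\le1/\log_jT$ for some $j$. The difference $1/\log_jT-t(T)$ is definable, nonnegative and tends to $0$, so it is eventually nonincreasing. Since the derivative of $-1/\log_jT$ is $1/(TL_j(T))$, we obtain
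\[
\frac c{m(k)}\le t(k)-t(3k)\le\frac1{\log_jk}-\frac1{\log_j3k}\le\frac{\log3}{L_j(k)} .
\]
This completes the proof of Theorem \ref{main2}. \qed

\begin{rem}[{\bf The three conditions differ}]\label{examples}
Let $k_n=2^{n^3}$, and let $M_k/M_{k-1}=n^2k_n$ for $k_{n-1}<k\le k_n$. This sequence is eventually log-convex and $\sum M_{k-1}/M_k<\infty$, so $C^M$ is not quasianalytic. However, $m(k)\le Cn^2$ for $k\le k_n$, so $\sum1/(km(k))=\infty$. Thus $X_0$ has no $C^M$ triangulation.

Next let $k_n=\lceil\exp_2(n^3)\rceil$, and let $M_k=k!\,(n^2\log k_n)^k$ for $k_{n-1}<k\le k_n$. Then $\sum1/(km(k))<\infty$, while $m(k_n)/L_j(k_n)\to0$ for every $j$. In this case $X_0$ has $C^M$ triangulations, but none of them is definable in $\Rexp$.
\end{rem}

\end{document}
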